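# Recentered Elastic Regularization and the Minimax Constant in Matrix Completion

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the estimation of a $d_1\times d_2$ matrix of rank $r$ and coherence $\mu_0$ from $n$ noisy entries. Sun and Zhang proved that a calibrated spectrum elastic net has mean squared error at most $32\sigma^2rd(\log d)/n$, where $d=d_1+d_2$, once $n$ is of order $r^2d\log d$. We recenter the elastic penalty at a pilot estimate and calibrate each singular value separately. As soon as $n$ exceeds a constant multiple of $\mu_0rd$, the resulting estimator has risk at most $(1+\epsilon)\sigma^2rd/n$ plus a term exponentially small in $n/(\mu_0rd)$. The second term can be removed, outside an event of small probability, when $n\ge C\mu_0rd\log d$. No condition is placed on the singular values, the noise level or the aspect ratio. Lower bounds show that the constant $1$ and the exponential term are both necessary.

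## 1 Introduction

Consider an unknown matrix $\Theta\in\mathbb R^{d_1\times d_2}$ of rank $r\ge1$ and observations
$$y_i=\Theta_{\omega_i}+\varepsilon_i,\qquad i=1,\dots,n,\tag{1}$$
where $n\le d_1d_2$ and the positions $\omega_i$ are iid uniform. The errors are iid, symmetric and independent of the positions, with variance $\sigma^2\ge0$ and $\mathbb E\varepsilon_i^4\le\kappa_4\sigma^4$. Write the singular value decomposition as $\Theta=UDV^\top=\sum_ks_ku_kv_k^\top$. We assume coherence at most $\mu_0$: the rows of $U$ and $V$ have squared lengths at most $\mu_0r/d_1$ and $\mu_0r/d_2$. Put
$$d=d_1+d_2,\qquad L=n/(\mu_0rd).$$

For $\sigma=0$, nuclear norm minimization recovers $\Theta$ exactly [3, 4, 7]. Hariri [13] and Yan et al. [26] recently showed that $L\ge C\log d$ suffices, which is the optimal order.

For $\sigma>0$, the bounds in [17, 23] on the mean squared error per entry are at best of order $\max(\sigma^2,\|\Theta\|_\infty^2)rd(\log d)/n$. The logarithm was removed in [16, 21], but these bounds do not vanish with $\sigma$. Sun and Zhang [24, Theorem 3] obtained the bound $32\sigma^2rd(\log d)/n$ for Gaussian errors. They require $n\ge Cr^2d\log d$, where $C$ depends on $\mu_0$, the joint coherence, the spikiness and the conditioning of $\Theta$. Other bounds proportional to $\sigma^2$ [5, 6, 15] also need a sample size superlinear in $r$, and they need $s_r$ to be large.

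We determine the best possible bound of this type, including its constant, and the order of the sample size at which it takes effect. For every $\epsilon>0$ we construct an estimator such that, whenever $L\ge C_\epsilon$,
$$\frac{\mathbb E\|\widehat\Theta-\Theta\|_F^2}{d_1d_2}\le(1+\epsilon)\frac{\sigma^2rd}{n}+e^{-cL}\,\frac{\|\Theta\|_F^2}{d_1d_2}.\tag{2}$$

Like the estimator of [24], ours combines a nuclear penalty, a squared norm penalty and a calibration. Our squared norm acts only on the part of the matrix that a pilot estimate leaves unexplained. Its bias is then proportional to the error of the pilot, so repeating the step removes the bias geometrically.

Several ingredients come from earlier work.

- The norm is a two-sided version of the mixed norm in [20].
- Iteration on fresh samples is used in [14], among others, and de-biasing across two half samples in [25].
- The calibration is of Efron–Morris type [9]. The formulas for perturbed singular vectors are those of [2, 11], which we prove here for growing rank and sparse noise.
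- The use of Grothendieck's inequality for sparse random matrices follows [18].

Section 2 describes the algorithm and Section 3 states the error bounds. Sections 4 and 5 contain the proofs.

We write $\|\cdot\|_N$, $\|\cdot\|_S$ and $\|\cdot\|_F$ for the nuclear, spectral and Frobenius norms, $|\cdot|$ for Euclidean length, and $E_\omega$ for the unit matrices. A *line* of a matrix is a row or a column. If $f(0)=0$, then $f(M)$ applies $f$ to the singular values of $M$. This map has the same Lipschitz constant in $\|\cdot\|_F$ as $f$. Soft thresholding at level $\lambda_1$ is denoted by $S(M)$. Constants may depend on $\kappa_4$. Finally,
$$\pi_0=\frac n{d_1d_2},\qquad \nu=\frac{\mu_0r}{d_1\wedge d_2},\qquad a=\frac{d_1}d,\qquad b=\frac{d_2}d,$$
so that $\pi_0/\nu\ge L$ and $ab\le1/4$.

## 2 An algorithm for recentered elastic regularization

We begin with the penalty. Define
$$\|Z\|_{\rm row}=\min\{\|B\|_F:\ Z=AB,\ \max_i|A_{i\cdot}|^2\le\nu\},\qquad \|Z\|_\diamond=\max(\|Z\|_{\rm row},\|Z^\top\|_{\rm row}).$$
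The square $\|Z\|_{\rm row}^2$ is the minimum of $\operatorname{tr}\Gamma$ subject to $\left(\begin{smallmatrix}\Pi&Z\\Z^\top&\Gamma\end{smallmatrix}\right)\succeq0$ and $\Pi_{ii}\le\nu$. It is convex, even and 2-homogeneous. Hence $\|\cdot\|_\diamond$ is a norm, computable by semidefinite programming. Its dual norm is written $\|\cdot\|_\diamond^*$.

Given a pilot $M$, let $\Pi$ minimize $\operatorname{tr}\{M^\top(I-\Pi)M\}$ subject to $0\preceq\Pi\preceq I$ and $\Pi_{ii}\le\nu$. Let $P$ project onto the eigenvectors of $\Pi$ with eigenvalue at least $1/2$. Obtain $Q$ from $M^\top$ in the same way, and set
$$\mathcal P_M^\perp Z=(I-P)Z(I-Q),\qquad \mathcal P_MZ=Z-\mathcal P_M^\perp Z.$$

**Lemma 1.** *For every $M$ and $\omega$, $\|\mathcal P_ME_\omega\|_F^2\le4\nu$ and $\|\mathcal P_M^\perp\Theta\|_\diamond\le6\|M-\Theta\|_F$. If $Z$ has rank at most $2r$, $\|Z\|_S\le H$, and all its lines have length at most $H\sqrt\nu$, then $\|\mathcal P_M^\perp Z\|_\diamond\le4H\sqrt r$.*

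*Proof.* We have $P\preceq2\Pi$, so $P_{ii}\le2\nu$, and likewise $Q_{jj}\le2\nu$. This gives the first claim.

Since $I-P\preceq2(I-\Pi)$ and $UU^\top$ is feasible, $\|(I-P)M\|_F^2\le2\|M-\Theta\|_F^2$. Hence $\|(I-P)\Theta\|_F$ is at most $(1+\sqrt2)\|M-\Theta\|_F$, and so is $\|\Theta(I-Q)\|_F$.

Suppose $\|A\|_S\le1$ and the rows of $A$ have length at most $\sqrt\nu$. The rows of $(I-P)A$ then have length at most $(1+\sqrt2)\sqrt\nu$, so
$$\|\mathcal P_M^\perp(AB)\|_{\rm row}\le(1+\sqrt2)\|B(I-Q)\|_F.$$
For the second claim take $A=U$. For the third take $A=Z/H$, with $B$ equal to $H$ times the projection onto the row space of $Z$. Transposes are treated identically. ∎

A *batch of intensity $q$* consists of a Poisson$(qd_1d_2)$ number of observations from (1). Its data at different entries are independent. Splitting a batch at random produces independent batches.

One *elastic step* takes a parameter $\gamma\in(0,1/10]$, two batches $\mathcal B_1,\mathcal B_2$ of intensity $p/2$ each, and two pilots $M_1,M_2$. Write $\mathcal P_t=\mathcal P_{M_t}$ and
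$$\tau^2=\sigma^2d/p,\qquad\lambda_1=\tau\sqrt{2+ab+\gamma},\qquad\lambda_2=\sqrt{\nu/p}.$$
The step forms the imputed matrix
$$\overline Y=\frac{M_1+M_2}2+\frac1p\sum_{t=1}^2\sum_{i\in\mathcal B_t}\{y_i-(M_t)_{\omega_i}\}E_{\omega_i}$$
and solves the convex problem
$$\widetilde\Theta=\mathop{\arg\min}_M\Big\{\tfrac12\|\overline Y-M\|_F^2+\lambda_1\|M\|_N+\lambda_2\sum_{t=1}^2\|\mathcal P_t^\perp M\|_\diamond^2\Big\}.\tag{3}$$
It returns the calibrated matrix $f(\widetilde\Theta)$, where
$$f(x)=\min\Big\{\frac x\gamma,\ x+\lambda_1-\frac{\tau^2}{x+\lambda_1}\Big\},\tag{4}$$
and $f(x)=x$ if $\sigma=0$. The function $f$ vanishes at zero and is $(1/\gamma)$-Lipschitz.

**Algorithm 1.** Fix $\gamma\in(0,1/10]$ and an integer $K\ge1$, and put $p=(1-\gamma)\pi_0$.

1. Draw $n'\sim\text{Poisson}((1-\gamma)n)$. If $n'>n$, return $0$. Otherwise split the first $n'$ observations at random into two halves of intensity $p/2$.
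2. Compute one pilot from each half.
   - Extract disjoint batches of intensities $p_0=p/8$ and $p_k=(1/K+2^{k-K})p/8$, $1\le k\le K$. These sum to at most $p/2$.
   - Let $M^{(0)}$ be zero (*zero start*), or a matrix of minimum nuclear norm that matches the entrywise sample means of batch $0$ (*interpolating start*).
   - For $k=1,\dots,K$, split batch $k$ in two at random. Obtain $M^{(k)}$ by an elastic step with parameter $1/10$, total intensity $p_k$ and both pilots equal to $M^{(k-1)}$.
3. Apply an elastic step with parameter $\gamma$ to the two full halves, pairing each half with the pilot $M^{(K)}$ computed from the other. Return the result $\widehat\Theta$.

The algorithm solves $O(K)$ semidefinite programs. It uses $\sigma$ and the product $\mu_0r$, but not $r$ itself.

## 3 Analysis of estimation accuracy

We first compare (3) with soft thresholding of a fully observed matrix. This comparison is deterministic.

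**Theorem 1.** *Let $\overline Y=N+W_0+W_1+W_2$ and $w=\|W_0+\mathcal P_1W_1+\mathcal P_2W_2\|_F$. For every matrix $M$,*
$$\begin{aligned}\|\widetilde\Theta-S(N)\|_F^2\le{}&4\|M-S(N)\|_F^2+8\lambda_1\|M-S(N)\|_N+6w^2\\&+\sum_{t=1}^2\Big\{\frac2{\lambda_2}(\|W_t\|_\diamond^*)^2+8\lambda_2\|\mathcal P_t^\perp M\|_\diamond^2\Big\}.\end{aligned}$$

The dual norm is controlled by the following bound, which involves only second moments and has no logarithm. It allows a batch of intensity $C\nu$ to reduce the error of an arbitrary pilot.

**Lemma 2.** *If $W$ has independent centered entries, then $\mathbb E(\|W\|_\diamond^*)^2\le50\pi\nu\,\mathbb E\|W\|_F^2$.*

We next identify the loss of one step. For $s\ge1$ let
$$z(s)=(s^2+1+ab/s^2)^{1/2},$$
and let $s_0>1$ solve $z(s_0)^2=2+ab+\gamma$. Taking $\tau=1$ in (4), put $\varphi(s)=f(z(s)-\lambda_1)$ and
$$\ell(s)=\begin{cases}s^2,&s<s_0,\\ s^2-2sz'(s)\varphi(s)+\varphi(s)^2,&s\ge s_0.\end{cases}$$
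Define $\rho\ge0$ by $\rho^2=\tau^2\sum_{k=1}^r\ell(s_k/\tau)$, with $\rho=0$ if $\sigma=0$.

**Theorem 2.** *We have $\rho^2\le(1+9\gamma)r\tau^2$. Moreover, for every $\eta>0$ there is a constant $C(\gamma,\eta)$ with the following property. If $C(\gamma,\eta)\nu\le p\le1$ and $\mathcal B_t$ is independent of $(M_t,\mathcal B_{3-t})$ for $t=1,2$, then*
$$\mathbb E\big(\|f(\widetilde\Theta)-\Theta\|_F-\rho\big)^2\le\eta\Big(r\tau^2+\max_t\mathbb E\|M_t-\Theta\|_F^2\Big).$$

Iterating this bound gives the main result.

**Theorem 3.** *There are constants $c_0,c,C>0$, and for each $\epsilon\in(0,1]$ a constant $C_\epsilon$, such that the following holds. Suppose $n\ge C_\epsilon\mu_0rd$, and run Algorithm 1 with $\gamma=\epsilon/15$ and $K=\lfloor c_0L\rfloor$.*

*(i) With the zero start, (2) holds.*

*(ii) With the interpolating start, if also $n\ge C\mu_0rd\log d$, there is an event $\mathcal E$ of probability at least $1-d^{-2}$ such that*
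$$\mathbb E\big[\|\widehat\Theta-\Theta\|_F^2\,1_{\mathcal E}\big]/(d_1d_2)\le(1+\epsilon)\,\sigma^2rd/n .$$

Part (ii) includes exact recovery when $\sigma=0$. Its bound does not involve $\mu_0$. One may therefore run the algorithm with the largest value of $\mu_0r$ allowed by the two sample size conditions, and then only $\sigma$ must be known.

To state the lower bounds, let $R(\alpha)$ be the minimax value of $\mathbb E\|\widehat\Theta-\Theta\|_F^2/(d_1d_2)$ over matrices of rank $r$ and coherence at most $\mu_0$ with $\|\Theta\|_F^2\le\alpha^2d_1d_2$.

**Theorem 4.** *Let the errors be Gaussian and $\mu_0\ge2$. For every $\epsilon\in(0,1]$ there is $C_\epsilon$ such that, if $L\ge C_\epsilon$ and $\alpha^2\ge C_\epsilon\sigma^2rd/n$,*
$$\max\Big\{(1-\epsilon)\frac{\sigma^2rd}n,\ e^{-8L}\alpha^2\Big\}\le R(\alpha)\le(1+\epsilon)\frac{\sigma^2rd}n+e^{-cL}\alpha^2.$$

Suppose that $L$ and $\alpha^2n/(\sigma^2rd)$ both diverge. The minimax risk is then $(1+o(1))\sigma^2rd/n$ if $L$ exceeds a large multiple of $\log\{\alpha^2n/(\sigma^2rd)\}$. It is of larger order if $L$ is below a small multiple of this logarithm.

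Compared with [24], Theorem 3(ii) replaces the factor $32\log d$ by $1+\epsilon$, and $\mu_0^2r^2$ in the sample size by $\mu_0r$. It also drops Gaussianity and the dependence on joint coherence, spikiness and conditioning. Part (i) removes the factor $\log d$ from the sample size.

Compared with [16, 17, 21, 23], the signal size in (2) is multiplied by $e^{-cL}$ instead of $rd/n$, at the price of a coherence assumption. Approximate recovery from $O(d)$ noiseless entries was obtained in [10] for bounded rank and condition number, under a special sampling scheme.

The closest result on the constant is that of Chen, Fan, Ma and Yan [6]. They obtain the sharp constant for a de-biased estimator and prove optimality among unbiased estimators. They require $s_r$ to be far above the noise, and their sample size is superlinear in $r$ and grows with $s_1/s_r$. Exact losses for singular value shrinkage with missing entries are derived in [8, 22], for fixed rank, a nonvanishing sampled fraction and a signal comparable to the noise in spectral norm. Theorems 3 and 4 are uniform over the spectrum of $\Theta$, and the lower bound applies to all estimators.

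Theorem 3 concerns Algorithm 1, not the original estimator of [24]. It bounds a risk, whereas [24] gives a tail bound at level $d^{-2}$. We also do not identify the best exponent $c$.

## 4 Proofs of Theorems 1 and 2

**Proof of Theorem 1.** Let $F(M)=\frac12\|N-M\|_F^2+\lambda_1\|M\|_N$, $x=\|\widetilde\Theta-S(N)\|_F$ and $\delta=\|M-S(N)\|_F$. Strong convexity and $\|N-S(N)\|_S\le\lambda_1$ give
$$x^2/2\le F(\widetilde\Theta)-F(S(N)),\qquad F(M)-F(S(N))\le\delta^2/2+2\lambda_1\|M-S(N)\|_N.$$
By the optimality of $\widetilde\Theta$,
$$F(\widetilde\Theta)-F(M)\le w(x+\delta)+\sum_t\Big\{\langle W_t,\mathcal P_t^\perp(\widetilde\Theta-M)\rangle+\lambda_2\|\mathcal P_t^\perp M\|_\diamond^2-\lambda_2\|\mathcal P_t^\perp\widetilde\Theta\|_\diamond^2\Big\}.$$
Two applications of $uv\le u^2/(4\lambda_2)+\lambda_2v^2$ bound each summand by $(\|W_t\|_\diamond^*)^2/(2\lambda_2)+2\lambda_2\|\mathcal P_t^\perp M\|_\diamond^2$. Add the three inequalities and use $w(x+\delta)\le x^2/4+3w^2/2+\delta^2/2$. ∎

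**Proof of Lemma 2.** Let $v_{ij}=\mathbb EW_{ij}^2$, with row sums $R_i$, column sums $C_j$ and total $T$. Lines of total variance zero may be ignored. Let $W'$ keep the entries with $R_i\ge C_j$, and let $W''=W-W'$. Put
$$\zeta=\max_{x\in\{\pm1\}^{d_1}}|W'^\top x|=\sup_{|y|\le1}\sum_i|\langle W'_{i\cdot},y\rangle|.$$
For $|y|\le1$, Cauchy–Schwarz gives
$$\sum_i\mathbb E|\langle W'_{i\cdot},y\rangle|\le\Big(\sum_iR_i\Big)^{1/2}\Big(\sum_{i,j:\,R_i\ge C_j}\frac{v_{ij}y_j^2}{R_i}\Big)^{1/2}\le\sqrt T .$$
Let $e_i$ be independent signs. By symmetrization and contraction [19, Lemma 6.3 and Theorem 4.12], the supremum of the centered process has $L^2$ norm at most $4(\mathbb E|\sum_ie_iW'_{i\cdot}|^2)^{1/2}\le4\sqrt T$. Hence $\mathbb E\zeta^2\le25T$.

The little Grothendieck inequality states that $\sum_{ij}G_{ij}\langle x_i,x_j\rangle\le\frac\pi2\max_{x\in\{\pm1\}^{d_1}}x^\top Gx$ whenever $G\succeq0$ and the vectors $x_i$ have length at most one. Apply it to $G=W'W'^\top$. If $Z=AB$ and $\max_i|A_{i\cdot}|^2\le\nu$, then
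$$\langle W',Z\rangle\le\|A^\top W'\|_F\|B\|_F\le\sqrt{\pi\nu/2}\;\zeta\,\|B\|_F.$$
Thus $\mathbb E(\|W'\|_\diamond^*)^2\le25\pi\nu T/2$. The transposed argument gives the same bound for $W''$, and the triangle inequality finishes the proof. ∎

The proof of Theorem 2 needs three propositions about the noise. Fix $\gamma$, suppose $\sigma>0$, and rescale so that $\tau=1$. In the rest of this section, constants may depend on $\gamma$, and $o(\cdot)$ refers to $p/\nu\to\infty$ with $p\le1$, uniformly in all other parameters. In this limit $r/(d_1\wedge d_2)\le\nu\to0$ and $pd\to\infty$. A random matrix is *negligible* if its expected squared Frobenius norm is $o(r)$.

For a $d_1\times d_2$ matrix $X$, write $\mathbf X=\left(\begin{smallmatrix}0&X\\X^\top&0\end{smallmatrix}\right)$. Put $\lambda_0=(2+ab+\gamma/2)^{1/2}$ and
$$\Xi_t=p^{-1}\sum_{i\in\mathcal B_t}\varepsilon_iE_{\omega_i},\qquad\Xi=\Xi_1+\Xi_2,\qquad w_\omega=\Xi_{1,\omega}^2+\Xi_{2,\omega}^2.$$
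The entries of $\Xi_1,\Xi_2$ are independent and symmetric, with $\mathbb Ew_\omega=1/d$ and $\mathbb Ew_\omega^2\le C/(pd^2)$.

**Proposition 1.** *There is a set $\mathcal D$ of entries, determined by $(w_\omega)$, with the following properties. Let $X^1$ be $\Xi$ with the entries in $\mathcal D$ set to zero, and let $X=X^1\,1\{\|X^1\|_S\le\lambda_0\}$. Then*
$$\mathbb E\sum_{\omega\in\mathcal D}w_\omega\le\frac{Cd_1d_2}{pd^2},\qquad\mathbb E\|X^1-X\|_F^2=o(1).\tag{5}$$
*The law of $(\Xi,X)$ is invariant under permutations and sign changes of rows and of columns.*

*Proof.* Take small constants $\beta,\theta>0$ with $\theta^2\le\beta/5$. Call a line *heavy* if its sum of $w_\omega$ exceeds its mean by more than $\beta$. Let $\mathcal D$ consist of the heavy lines and the entries with $w_\omega>\theta^2$. The invariance is clear.

Apply Chebyshev's inequality to the other entries of the two lines through $\omega$, which are independent of $w_\omega$. This gives
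$$\mathbb Ew_\omega1\{\omega\in\mathcal D\}\le\theta^{-2}\mathbb Ew_\omega^2+\frac C{pd}\mathbb Ew_\omega\le\frac C{pd^2},$$
the first part of (5). Since $\|X^1\|_F^2\le2\theta^2d^2$, the second part follows once $\mathbb P(\|X^1\|_S>\lambda_0)=O(d^{-3})$.

Let $X^0_\omega=\Xi_\omega1\{w_\omega\le\theta^2\}$ and $A=\mathbf X^0$. The nonbacktracking matrix of $A$ is $B_{(i,j),(k,l)}=A_{kl}1\{j=k,\ i\ne l\}$. We use this consequence of [1, Theorem 2.5]:

> For each $\beta>0$ there is $q$ such that, if a symmetric $d\times d$ matrix has independent centered entries on and above the diagonal, with variances at most $1/d$ and absolute values at most $1/q$, then its nonbacktracking matrix has spectral radius below $1+\beta$ with probability $1-O(d^{-3})$.

It applies to $A$ when $\theta$ is small enough. For $x\ge1+\beta$, form the Ihara–Bass matrix, as in [1]:
$$J(x)_{ij}=\Big(1+\sum_k\frac{A_{ik}^2}{x^2-A_{ik}^2}\Big)1\{i=j\}-\frac{xA_{ij}}{x^2-A_{ij}^2}.$$
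Suppose $J(x)u=0$ with $u\ne0$, and set $v_{ij}=(xu_j-A_{ij}u_i)/(x^2-A_{ij}^2)$. Then $\sum_lA_{jl}v_{jl}=u_j=xv_{ij}+A_{ij}v_{ji}$, so $v\neq0$ and $Bv=xv$. On the above event $J(x)$ is therefore nonsingular for all $x\ge1+\beta$. Since $J(x)\to I$ as $x\to\infty$, we get $J(1+\beta)\succ0$.

Along a line, the variables $2\Xi_{1,\omega}\Xi_{2,\omega}1\{w_\omega\le\theta^2\}$ are independent, centered and bounded by $\theta^2$, with total variance at most $1/d$. By Bennett's inequality their sum exceeds $\beta$ with probability at most $\{e/(d\beta\theta^2)\}^{\beta/\theta^2}=O(d^{-5})$. Outside these events, the rows and columns of $X^0$ that are not heavy have squared lengths at most $b+2\beta$ and $a+2\beta$ respectively.

Restrict $J(x)$, with $x=1+\beta$, to those lines. Its diagonal entries are at most $1+b+2\beta$ for rows and $1+a+2\beta$ for columns. Its off-diagonal block, multiplied by $-x$, differs from $X^1$ by the entries $A_{ij}^3/(x^2-A_{ij}^2)$, whose absolute line sums are at most $3\theta$. Positivity gives
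$$\|X^1\|_S\le(1+\beta)\sqrt{(1+a+2\beta)(1+b+2\beta)}+3\theta.$$
As $(1+a)(1+b)=2+ab$, this is at most $\lambda_0$ for small $\beta$ and $\theta$. ∎

Let $F_1,F_2$ be the symmetrized Marchenko–Pastur laws whose transforms $g_j(z)=\int(z-x)^{-1}dF_j(x)$ solve
$$g_1=1/(z-bg_2),\qquad g_2=1/(z-ag_1).\tag{6}$$
They are supported in $[-\sqrt2,\sqrt2]$ and depend continuously on $a\in[0,1]$. The solution of (6) that vanishes at infinity satisfies, at $z=z(s)$ with $s>1$,
$$zg_1=1+b/s^2,\qquad zg_2=1+a/s^2,\qquad g_1g_2=1/s^2.\tag{7}$$

Put $\mathbf U=\operatorname{diag}(U,V)$ and $\mathbf m_h=\operatorname{diag}(I_r\int x^hdF_1,\ I_r\int x^hdF_2)$. Call a matrix *regular* if it equals $\sum_{h\ge0}\mathbf X^h\mathbf UA_h$ for deterministic $A_h$ with $\|A_h\|_S\le C\lambda_1^{-h}$. Regular matrices have bounded spectral norm. By the block structure of $\mathbf X$, they remain regular when their first $d_1$ or last $d_2$ rows are set to zero.

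**Proposition 2.** *If $\Psi,\Psi'$ are regular with coefficients $A_h,A'_h$, then $\Psi^\top\Psi'-\sum_{h,h'}A_h^\top\mathbf m_{h+h'}A'_{h'}$ is negligible. Moreover, $\mathbb E\sum_i|\Psi_{i\cdot}|^4\le C\nu r$.*

*Proof.* Let $G=(z-\boldsymbol\Xi)^{-1}$ with $\operatorname{Im}z\ge2$. Let $t_1,t_2$ be the traces of its two diagonal blocks divided by $d$. For $i\le d_1$, the Schur complement formula gives
$$G_{ii}^{-1}=z-\sum_{j,k}\boldsymbol\Xi_{ij}\boldsymbol\Xi_{ik}G^{(i)}_{jk},$$
where $G^{(i)}$ is the resolvent with index $i$ removed. Given $G^{(i)}$, the sum has variance $O(1/(pd))$. Its conditional mean is $t_2+O(1/d)$, because removing an index is a perturbation of rank two. Thus $G_{ii}=1/(z-t_2)+o(1)$ in $L^2$. Likewise $G_{ii}=1/(z-t_1)+o(1)$ for $i>d_1$.

The map $t\mapsto1/(z-t)$ is $\frac14$-Lipschitz on the lower half plane. Averaging over $i$ and comparing with (6), we find $G_{ii}=g_j(z)+o(1)$ in $L^2$, where $j$ is the block containing $i$.

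By (5), $\mathbb E\|X-\Xi\|_F^2=o(d_1\wedge d_2)$. The resolvent identity and permutation invariance give the same approximation for the diagonal of $(z-\mathbf X)^{-1}$. Since $\|X\|_S\le2$, convergence of transforms implies convergence of moments. So $(\mathbf X^h)_{ii}=\int x^hdF_j+o(1)$ in $L^2$ for each fixed $h$.

For diagonal $D$ we have $\|\mathbf U^\top D\mathbf U\|_F^2\le\sum_iD_{ii}^2|\mathbf U_{i\cdot}|^2$. Hence the diagonal of $\mathbf X^h$ contributes $\mathbf m_h$ plus a negligible matrix to $\mathbf U^\top\mathbf X^h\mathbf U$. By sign invariance we may replace $(\mathbf X^h)_{ij}$ by $e_ie_j(\mathbf X^h)_{ij}$, with independent signs $e_i$. The off-diagonal contribution then has expected squared norm at most
$$2\,\mathbb E\sum_{i\ne j}(\mathbf X^h)_{ij}^2|\mathbf U_{i\cdot}|^2|\mathbf U_{j\cdot}|^2\le4\nu r\lambda_0^{2h}=o(r).$$
So $\mathbf U^\top\mathbf X^h\mathbf U-\mathbf m_h$ is negligible. The $(h,h')$ term of the error in the proposition has norm at most $C\sqrt r(\lambda_0/\lambda_1)^{h+h'}$, and the first claim follows by dominated convergence.

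The same signs give
$$\mathbb E\sum_i|(\mathbf X^h\mathbf U)_{i\cdot}|^4\le3\,\mathbb E\sum_i\Big(\sum_j(\mathbf X^h)_{ij}^2|\mathbf U_{j\cdot}|^2\Big)^2\le6\nu r\lambda_0^{4h}.$$
Minkowski's inequality yields the second claim. ∎

**Proposition 3.** *Let $N=\Theta+X$. There is a random matrix $M^*$ such that $M^*-S(N)$ is negligible and $\|f(M^*)-\Theta\|_F=\rho$. The matrix $Z=M^*-\Theta$ has rank at most $2r$ and $\|Z\|_S\le C$. If $H\to\infty$, setting to zero the lines of $Z$ longer than $H\sqrt\nu$ changes $Z$ by a negligible matrix.*

*Proof. Step 1: approximate singular vectors.* Let $\mathcal I=\{k:s_k\ge s_0\}$. For $k\in\mathcal I$ put $z_k=z(s_k)$, evaluate $g_1,g_2$ at $z_k$, and set $c_{jk}=\{g_js_kz'(s_k)\}^{1/2}$. By (7),
$$c_{1k}c_{2k}=z'(s_k),\qquad \frac{c_{1k}}{g_1}=s_kc_{2k},\qquad\frac{c_{2k}}{g_2}=s_kc_{1k},\qquad z_k^2(1-c_{1k}^2)=a\Big(1+\frac b{s_k^2}\Big)^2.\tag{8}$$
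The last identity also holds for $c_{2k}$ with $a$ and $b$ exchanged. Define
$$\phi_k=(z_k-\mathbf X)^{-1}\binom{c_{1k}u_k/g_1}{c_{2k}v_k/g_2},\qquad\psi_k=z_k\Big\{\phi_k-\binom{c_{1k}u_k}{c_{2k}v_k}\Big\}.$$

The matrix $\Psi$ with columns $\psi_k$ is regular, uniformly in the $s_k$. Indeed, in the Neumann series its coefficients at $h=0$ are $-bg_2c_{1k}$ and $-ag_1c_{2k}$, and those at $h\ge1$ are at most $z_k^{1-h}$ in absolute value. Let $\Psi_1,\Psi_2$ be its upper and lower blocks.

We compute inner products with each $\mathbf U^\top\mathbf X^h\mathbf U$ replaced by $\mathbf m_h$. After this replacement:

- Vectors with different indices $k$ are orthogonal.
- The two blocks of $\phi_k$ have inner products $c_{1k}$ and $c_{2k}$ with $u_k$ and $v_k$.
- The sum of their squared lengths is $-\sum_jc_{jk}^2g_j'/g_j^2=-s_kz'(s_k)\frac{d}{dz}\log(g_1g_2)=2$, by (7).
- The difference of their squared lengths is $c_{1k}^2/(z_kg_1)-c_{2k}^2/(z_kg_2)=0$.

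The last item uses $(z-\mathbf X)^{-1}\Sigma(z-\mathbf X)^{-1}=\Sigma(z^2-\mathbf X^2)^{-1}$ for $\Sigma=\operatorname{diag}(I,-I)$.

Proposition 2 now shows that $U^\top\Psi_1$ and $\Psi_1^\top\Psi_1-D_1^2$ are negligible, where $D_1=\operatorname{diag}\{z_k(1-c_{1k}^2)^{1/2}\}$. Since $2r\le d_1$, there is a polar decomposition $(I-UU^\top)\Psi_1=OT$ in which $O$ has orthonormal columns orthogonal to $U$. The Powers–Størmer inequality gives
$$\|T-D_1\|_F^2\le\|T^2-D_1^2\|_N\le\sqrt r\|T^2-D_1^2\|_F.$$
So $\widetilde\Psi_1=OD_1$ differs negligibly from $\Psi_1$. Construct $\widetilde\Psi_2$ in the same way. The vectors
$$\hat u_k=c_{1k}u_k+\tilde\psi_{1k}/z_k,\qquad\hat v_k=c_{2k}v_k+\tilde\psi_{2k}/z_k$$
form matrices $\widehat U,\widehat V$ with exactly orthonormal columns. Let $\Lambda=\operatorname{diag}(z_k)$ and
$$M^*=\widehat U(\Lambda-\lambda_1I)\widehat V^\top.$$
Orthogonality across $k$ and the first identity in (8) give $\|f(M^*)-\Theta\|_F^2=\sum_k\ell(s_k)=\rho^2$.

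*Step 2: the matrix $Z$.* We can write $Z=[U,\widetilde\Psi_1]\,\Gamma\,[V,\widetilde\Psi_2]^\top$, where $\Gamma$ is a direct sum of blocks of size at most two. For $k\notin\mathcal I$ the block is $-s_k$. For $k\in\mathcal I$ its entries are
$$(z_k-\lambda_1)z'(s_k)-s_k,\qquad (z_k-\lambda_1)c_{jk}/z_k\ \ (j=1,2),\qquad (z_k-\lambda_1)/z_k^2.$$
All are bounded, because $z_kz'(s_k)=s_k-ab/s_k^3$. Also $\|\widetilde\Psi_j\|_S\le2$ by (8). Hence $Z$ has rank at most $2r$ and $\|Z\|_S\le C$.

Line $i$ of $Z$ has length $x_i\le x_i'+x_i''$, where $x_i'=C(|\mathbf U_{i\cdot}|+|\Psi_{i\cdot}|)$ and $x_i''=C|(\widetilde\Psi-\Psi)_{i\cdot}|$. Therefore
$$x_i^2\,1\{x_i>H\sqrt\nu\}\le16x_i'^4/(H^2\nu)+4x_i''^2.$$
By Proposition 2 the expected sum over $i$ is at most $Cr/H^2+o(r)$. This proves the last claim.

*Step 3: comparison with $S(N)$.* By (8),
$$(z_k-\mathbf N)\binom{\hat u_k}{\hat v_k}=(I-\mathbf X/z_k)(\tilde\psi_k-\psi_k).$$
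Thus $N\widehat V-\widehat U\Lambda$ and $N^\top\widehat U-\widehat V\Lambda$ are negligible. It follows that
$$N=\widehat U\Lambda\widehat V^\top+N^\perp+\Delta,\qquad N^\perp=(I-\widehat U\widehat U^\top)N(I-\widehat V\widehat V^\top),$$
where $\Delta$ is negligible and has rank at most $2r$. Since $N^\perp$ is a compression of $X-Z$, we have $\|N^\perp\|_S\le C$.

Now $S(N-\Delta)=M^*+S(N^\perp)$ and $S$ is 1-Lipschitz. It therefore suffices to prove $\mathbb E\Phi(N^\perp)=o(r)$, where $\Phi(M)=\|S(M)\|_N$. The function $\Phi$ is convex and 1-Lipschitz in the nuclear norm, so
$$\mathbb E\Phi(N)=\sum_{k\in\mathcal I}(z_k-\lambda_1)+\mathbb E\Phi(N^\perp)+o(r).\tag{9}$$

Suppose first that $|\mathcal I|=r$. If $N^\perp$ has $j$ singular values at least $\lambda_1$, then $N-\Delta$ has $r+j$ such values. The $(r+1)$th singular value of $N$ is at most $\lambda_0$. Mirsky's inequality gives $j(\lambda_1-\lambda_0)^2\le\|\Delta\|_F^2$, and so $\mathbb E\Phi(N^\perp)=o(r)$.

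In general, $\Theta$ is a convex combination of the matrices obtained by replacing each $s_k$, $k\notin\mathcal I$, by $\pm s_0$. These matrices have the same coherence and fall under the first case. Since $z(s_0)=\lambda_1$, convexity gives $\mathbb E\Phi(N)\le\sum_{k\in\mathcal I}(z_k-\lambda_1)+o(r)$. Comparison with (9) completes the proof. ∎

**Proof of Theorem 2.** We first bound $\ell$. If $s\ge s_0$ and $\varphi(s)=z(s)-1/z(s)$, direct calculation gives
$$\ell(s)=\frac{s^2+3ab+3(ab)^2/s^4}{s^2+1+ab/s^2}\le1,$$
because $3ab\le1\le s$.

If instead the minimum in (4) is attained by its first term, then $z(s)\le\lambda_1/(1-\gamma)$. Since $z^2$ has derivative at least $3/4$ as a function of $s^2\ge1$, this forces $s^2\le1+9\gamma$. The expression for $\ell$ is convex in $\varphi\in[0,z-1/z]$, so $\ell(s)\le\max(s^2,1)\le1+9\gamma$. Finally, $\ell(s)\le s_0^2\le1+4\gamma/3$ for $s<s_0$. This proves the first claim.

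For the second, put $e^2=\max_t\mathbb E\|M_t-\Theta\|_F^2$, and suppose first that $\tau=1$. Let $\mathcal H_t$ multiply each entry by its number of observations in $\mathcal B_t$. Then $\overline Y=N+W_0+W_1+W_2$ with
$$N=\Theta+X,\qquad W_0=X^1-X,\qquad W_t=(\mathcal H_t/p-1/2)(\Theta-M_t)+\Xi_t1_{\mathcal D}.$$

Given $M_t$, the first part of $W_t$ has independent centered entries with total variance $\|M_t-\Theta\|_F^2/(2p)$. The second part has independent centered entries given $M_t$, $\Xi_{3-t}$ and the absolute values of the entries of $\Xi_t$. Apply Lemmas 1 and 2 to each part conditionally and use (5):
$$\mathbb E\|\mathcal P_tW_t\|_F^2+\mathbb E(\|W_t\|_\diamond^*)^2\le C(\nu/p)(e^2+1)=C\lambda_2^2(e^2+1).$$

Take $H=\lambda_2^{-1/4}$. Let $Z^\circ$ be the trimmed matrix of Proposition 3, and put $M=\Theta+Z^\circ$. Then $M-S(N)$ is negligible. Its rank is at most $4r$, because $\|X\|_S<\lambda_1$ implies that $S(N)$ has rank at most $r$. So its expected nuclear norm is $o(r)$. By Lemma 1,
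$$\mathbb E\|\mathcal P_t^\perp M\|_\diamond^2\le C(e^2+H^2r).$$

Theorem 1 now gives $\mathbb E\|\widetilde\Theta-S(N)\|_F^2\le o(r)+C\lambda_2e^2$. By Proposition 3 a bound of the same form holds for $\widetilde\Theta-M^*$. The claim follows from
$$\big|\|f(\widetilde\Theta)-\Theta\|_F-\rho\big|\le\|f(\widetilde\Theta)-f(M^*)\|_F\le\gamma^{-1}\|\widetilde\Theta-M^*\|_F.$$

If $\sigma=0$, apply Theorem 1 with $N=M=\Theta$. The same estimates give $\mathbb E\|\widetilde\Theta-\Theta\|_F^2\le C\lambda_2e^2$. ∎

## 5 Proofs of Theorems 3 and 4

**Proof of Theorem 3.** We analyze the procedure as if $n'$ observations were always available. It agrees with Algorithm 1 unless $n'>n$. Since $n\le d^2$ implies $d\ge L$, we have $n\ge L^2$. For $L\ge C_\epsilon$, therefore,
$$\mathbb P(n'>n)\le e^{-\gamma^2n/2}\le e^{-L}.\tag{10}$$

Let $C_0=C(1/10,1/8)$ from Theorem 2 and $c_0=1/(9C_0)$. Then $p_k\ge p/(8K)\ge C_0\nu$. Write $\tau^2=\sigma^2d/p$ and $\delta_k=\mathbb E\|M^{(k)}-\Theta\|_F^2$. Theorem 2 gives
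$$\delta_k\le\frac{\delta_{k-1}}4+\frac{5r\sigma^2d}{p_k}\le\frac{\delta_{k-1}}4+40\cdot2^{K-k}r\tau^2,$$
so $\delta_K\le4^{-K}\delta_0+80r\tau^2$.

In the last step each half is independent of the other half and of the pilot built from it. Theorem 2 with $\eta=\gamma^2/100$ yields
$$\begin{aligned}\mathbb E\|\widehat\Theta-\Theta\|_F^2&\le(1+\gamma)\rho^2+(1+\gamma^{-1})\eta(r\tau^2+\delta_K)\\&\le(1+11\gamma)r\tau^2+\frac\gamma{90}\big(81r\tau^2+4^{-K}\delta_0\big).\end{aligned}\tag{11}$$
Also $(1+12\gamma)r\tau^2/(d_1d_2)\le(1+\epsilon)\sigma^2rd/n$. For the zero start, $\delta_0=\|\Theta\|_F^2$, and (i) follows from (10) and (11).

For (ii), batch $0$ reveals entries independently with probability $q=1-e^{-p/8}\ge p/16$. We use the following result of Hariri [13, Theorem 2.1, and Lemma 2.2 with its proof]:

> If $q\ge C\nu\log d$, then with probability at least $1-d^{-3}$, every matrix $H$ vanishing on the revealed entries satisfies
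> $$\|\Theta+H\|_N-\|\Theta\|_N\ge\tfrac12\|H^\perp\|_N,\qquad\|H-H^\perp\|_F\le(2/q)\|H^\perp\|_F,$$
> where $H^\perp=(I-UU^\top)H(I-VV^\top)$.

Let $\bar\varepsilon$ contain the mean errors at the revealed entries and zeros elsewhere. Then $M^{(0)}=\Theta+\bar\varepsilon+H$ for such an $H$. Since $\|M^{(0)}\|_N\le\|\Theta+\bar\varepsilon\|_N$, we have $\|\Theta+H\|_N-\|\Theta\|_N\le2\|\bar\varepsilon\|_N$. On the above event, therefore,
$$\|M^{(0)}-\Theta\|_F\le(1+12/q)\|\bar\varepsilon\|_N\le13d\|\bar\varepsilon\|_N.$$

For the analysis, replace $M^{(0)}$ by $\Theta$ in either half where this event fails. The replacement preserves all the independence used above. Since $\mathbb E\|\bar\varepsilon\|_N^2\le d^3\sigma^2$, it gives $\delta_0\le169d^5\sigma^2$. For $L\ge C\log d$ we then have $4^{-K}\delta_0\le\sigma^2\le r\tau^2$, so (11) is at most $(1+12\gamma)r\tau^2$. The modified procedure agrees with Algorithm 1 on an event $\mathcal E$ of probability at least $1-2d^{-3}-e^{-L}\ge1-d^{-2}$. ∎

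**Proof of Theorem 4.** The upper bound is Theorem 3(i). We prove the two lower bounds separately.

*The noise term.* We use the van Trees method [12]. Suppose $\sigma>0$. Put $\tau^2=\sigma^2d/\pi_0$, $s=J\tau$ and $t=\tau\sqrt{J/d}$, where $J\ge100$ is a large constant.

By the Schur–Horn theorem, choose $U,V$ with $r$ orthonormal columns and rows of equal length. Let $A\in\mathbb R^{d_1\times r}$ and $B\in\mathbb R^{d_2\times r}$ have iid entries with density $t^{-1}\cos^2\{\pi x/(2t)\}$ on $[-t,t]$. This density has Fisher information $\pi^2/t^2$. Set
$$\widetilde U=U+A/s,\qquad\widetilde V=V+B/s,\qquad\Theta=s\widetilde U\widetilde V^\top.$$

Let $\varepsilon=\sum_i\varepsilon_iE_{\omega_i}$. Its entries are uncorrelated, with variance $\pi_0\sigma^2$. The gradients $S_A,S_B$ of the joint log density equal $\sigma^{-2}\varepsilon\widetilde V$ and $\sigma^{-2}\varepsilon^\top\widetilde U$ plus the prior scores. Put $Y=S_AV^\top+US_B^\top$. For a bounded estimator, integration by parts gives
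$$\mathbb E\langle\widehat\Theta-\Theta,Y\rangle=d_1\mathbb E\operatorname{tr}(\widetilde V^\top V)+d_2\mathbb E\operatorname{tr}(\widetilde U^\top U)=rd.$$
Moreover,
$$\mathbb E\|Y\|_F^2=\frac{\pi_0}{\sigma^2}\big(d_1\mathbb E\|\widetilde V\|_F^2+d_2\mathbb E\|\widetilde U\|_F^2+2r^2\big)+\frac{\pi^2rd}{t^2}\le\frac{\pi_0rd}{\sigma^2}\Big(1+\frac{11}J+\frac{2r}d\Big).$$
By Cauchy–Schwarz, the Bayes risk is at least $r\tau^2/(1+11/J+2r/d)$.

It remains to restrict the prior to the parameter class. The standard norm bound for matrices with independent bounded centered entries shows that, with probability at least $1-4e^{-d}$, both $\|A\|_S$ and $\|B\|_S$ are at most $Ct\sqrt d\le s/10$. The rows of $\widetilde U$ always have length at most $1.1\sqrt{r/d_1}$, and similarly for $\widetilde V$. On this event $\Theta$ has rank $r$, coherence at most $(1.1/0.9)^2<2$, and $\|\Theta\|_F\le2s\sqrt r$. It belongs to the class if $C_\epsilon\ge4J^2$.

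Projecting an estimator onto the Frobenius ball of radius $2s\sqrt r$ does not increase its loss at these matrices. After projection, the complementary event contributes at most $CJ^2r^2\tau^2e^{-d}$ to the Bayes risk. Since $r/d\le1/L$, the bound follows by choosing first $J$ and then $C_\epsilon$ large.

*The exponential term.* We adapt the missed-row argument of [4]. Assume $d_1\le d_2$ and put $l_j=\lceil d_j/(\mu_0r)\rceil$. Since $\mu_0r\le d_1$ and $\mu_0\ge2$, we have $l_j\le2d_j/(\mu_0r)\le d_j/r$.

Let $\Theta$ consist of $r$ constant blocks of size $l_1\times l_2$ on disjoint rows and columns, with each column multiplied by an independent random sign. Scale it so that $\|\Theta\|_F^2=\alpha^2d_1d_2$. Every such matrix belongs to the class. The nonzero entries of a given column are all unobserved with probability
$$\{1-l_1/(d_1d_2)\}^n\ge\exp\{-4n/(\mu_0rd_2)\}\ge e^{-8L}.$$
On that event the sign of the column is independent of the data, so the expected squared error in the column is at least its squared length. Summing over columns gives $R(\alpha)\ge e^{-8L}\alpha^2$. ∎

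## References

1. F. Benaych-Georges, C. Bordenave and A. Knowles. Spectral radii of sparse random matrices. *Ann. Inst. H. Poincaré Probab. Statist.* 56, 2020.
2. F. Benaych-Georges and R. R. Nadakuditi. The singular values and vectors of low rank perturbations of large rectangular random matrices. *J. Multivariate Anal.* 111, 2012.
3. E. J. Candès and B. Recht. Exact matrix completion via convex optimization. *Found. Comput. Math.* 9, 2009.
4. E. J. Candès and T. Tao. The power of convex relaxation: near-optimal matrix completion. *IEEE Trans. Inform. Theory* 56, 2010.
5. Y. Chen, Y. Chi, J. Fan, C. Ma and Y. Yan. Noisy matrix completion: understanding statistical guarantees for convex relaxation via nonconvex optimization. arXiv:1902.07698.
6. Y. Chen, J. Fan, C. Ma and Y. Yan. Inference and uncertainty quantification for noisy matrix completion. arXiv:1906.04159.
7. L. Ding and Y. Chen. Leave-one-out approach for matrix completion: primal and dual analysis. *IEEE Trans. Inform. Theory* 66, 2020.
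8. E. Dobriban, W. Leeb and A. Singer. Optimal prediction in the linearly transformed spiked model. arXiv:1709.03393.
9. B. Efron and C. Morris. Empirical Bayes on vector observations: an extension of Stein's method. *Biometrika* 59, 1972.
10. D. Gamarnik, Q. Li and H. Zhang. Matrix completion from $O(n)$ samples in linear time. *COLT*, 2017.
11. M. Gavish and D. L. Donoho. Optimal shrinkage of singular values. *IEEE Trans. Inform. Theory* 63, 2017.
12. R. D. Gill and B. Y. Levit. Applications of the van Trees inequality: a Bayesian Cramér–Rao bound. *Bernoulli* 1, 1995.
13. E. Hariri. Optimal matrix completion. arXiv:2611.40571, version of November 2026.
14. J. Kelner, J. Li, A. Liu, A. Sidford and K. Tian. Matrix completion in almost-verification time. *FOCS*, 2023.
15. R. H. Keshavan, A. Montanari and S. Oh. Matrix completion from noisy entries. arXiv:0906.2027.
16. O. Klopp. Matrix completion by singular value thresholding: sharp bounds. arXiv:1502.00146.
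17. V. Koltchinskii, K. Lounici and A. B. Tsybakov. Nuclear-norm penalization and optimal rates for noisy low-rank matrix completion. *Ann. Statist.* 39, 2011.
18. C. M. Le, E. Levina and R. Vershynin. Concentration and regularization of random graphs. *Random Structures Algorithms* 51, 2017.
19. M. Ledoux and M. Talagrand. *Probability in Banach Spaces.* Springer, 1991.
20. K. Lee, R. S. Srinivasa, M. Junge and J. Romberg. Approximately low-rank recovery from noisy and local measurements by convex program. arXiv:2110.15205.
21. D. Liu and H. Weng. Sharp bounds for multiple models in matrix completion. arXiv:2411.13199.
22. R. R. Nadakuditi. OptShrink: an algorithm for improved low-rank signal matrix denoising by optimal, data-driven singular value shrinkage. arXiv:1306.6042.
23. S. Negahban and M. J. Wainwright. Restricted strong convexity and weighted matrix completion: optimal bounds with noise. *J. Mach. Learn. Res.* 13, 2012.
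24. T. Sun and C.-H. Zhang. Calibrated elastic regularization in matrix completion. *NIPS*, 2012. arXiv:1211.2264.
25. D. Xia and M. Yuan. Statistical inferences of linear forms for noisy matrix completion. arXiv:1909.00116.
26. H. Yan, Y. Cao, Y. Tong, Q. Zhang, C. Lu, X. Hu and B. Zhou. Achieving order-optimal matrix completion via nuclear norm minimization. arXiv:2612.05894.
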